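\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand\bR{\mathbb{R}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cS{\mathcal{S}}
\newcommand\cV{\mathcal{V}}
\newcommand\frm{\mathfrak{m}}
\newcommand\dv{\operatorname{div}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Uniqueness by transport noise]
{On uniqueness by transport noise for Leray--Hopf solutions
to the Navier--Stokes equations}
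\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q30, 35R60, 60H15, 60H50}
\keywords{Stochastic Navier--Stokes equations, Leray--Hopf solutions,
pathwise uniqueness, transport noise, regularisation by noise}

\begin{abstract}
We show that an energy-conserving transport noise restores the uniqueness of
Leray--Hopf solutions to the Navier--Stokes equations in $\bR^3$. For one
explicit time-dependent noise, of arbitrarily small total variance, the Cauchy
problem is almost surely locally well-posed for every initial velocity of
finite energy. For any given initial velocity, a suitable arbitrarily weak
noise yields uniqueness for all times. Nothing beyond the energy inequality is
required of the solutions.
\end{abstract}

\maketitle

\section{Introduction}

A viscous incompressible fluid filling $\bR^3$ is governed by the
Navier--Stokes equations
\begin{equation}\label{NS}
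\partial_tu=\Delta u-u\cdot\nabla u-\nabla p,\qquad \dv u=0,\qquad
u|_{t=0}=u_0 .
\end{equation}
For every divergence-free $u_0\in L_2$ there is a weak solution satisfying the
energy inequality
\begin{equation}\label{EI}
\|u_t\|^2+2\int_0^t\|Du_r\|^2\,dr\le\|u_0\|^2,
\end{equation}
where $\|\cdot\|$ is the norm in $L_2$; see Leray \cite{Le} and Hopf \cite{Ho}.
Such a solution is unique if it satisfies the Ladyzhenskaya--Prodi--Serrin
condition \cite{Pr,Se}. Without an extra condition uniqueness fails. A
mechanism was proposed by Jia and \v Sver\'ak \cite{JS}, and an example with an
external force was given by Albritton, Bru\'e and Colombo \cite{ABC}. For
\eqref{NS} itself, the recent preprints \cite{HWY} (with computer assistance)
and \cite{HQSZ} construct infinitely many Leray--Hopf solutions with a common
initial velocity.

If the fluid particles are also advected by a velocity field which is white in
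time, then \eqref{NS} is replaced with
\begin{equation}\label{SNS}
du=(\Delta u-u\cdot\nabla u-\nabla p)\,dt
+(\sigma^k\cdot\nabla u-\nabla q^k)\circ dw^k,\qquad \dv u=0,
\end{equation}
see Mikulevicius and Rozovskii \cite{MR1,MR2}. Here the $w^k$ are independent
Wiener processes and the $\sigma^k$ are divergence-free vector fields. This
noise neither adds nor removes energy, so Leray--Hopf solutions of \eqref{SNS}
are defined by the same inequality \eqref{EI}, path by path.

Gy\"ongy and Krylov \cite{GK} proved a conditional uniqueness theorem for a
class of equations including \eqref{SNS}. Two solutions coincide if both are
\emph{admissible}, that is, sums of a function bounded in a critical Morrey
space and a function from $L_2([0,T],L_\infty)$, and if one of the two Morrey
norms is small. The noise plays no helpful role in that theorem. It is a
long-standing question whether noise can make such conditions unnecessary, as
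it does for the linear transport equation \cite{FGP}; see \cite{Fl}.

The purpose of this paper is to show that it can. Let
$\sigma^k_t(x)\,dw^k_t$ be a homogeneous isotropic Gaussian field whose
intensity is $\kappa_t$ and whose spatial frequencies are of order
$\Lambda_t$. The first of our results, Theorem \ref{thm1}, says the following.

\medskip
\emph{Let $\kappa_t=At^{-\beta}$ and $\Lambda_t=t^{-160}$ for $t\le1$, where
$1/5<\beta<1$ and $A>0$ is arbitrarily small. Then for every divergence-free
$u_0\in L_2$ there is an almost surely positive stopping time up to which
\eqref{SNS} has exactly one Leray--Hopf solution. This solution is strong for
$t>0$ and depends Lipschitz continuously on $u_0$ in $L_2$.}
\medskip

Thus a single noise makes the problem well-posed in the supercritical space
$L_2$, and in particular for the data of \cite{HWY,HQSZ}. Theorem \ref{thm2} is
global in time. For each $u_0\in L_2$ and $q<10$ there is a non-random
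$\sigma$, arbitrarily small in $L_q([0,\infty),L_\infty)$, for which
uniqueness and regularity hold for all times with probability close to one.
With a predictable $\sigma$, uniqueness holds for all times almost surely.
Finally, Theorem \ref{thm3} shows that a bounded $\sigma$ is enough for a class
of critical data of any size, which includes the singularities of order
$|x|^{-1}$ used in \cite{JS,HWY}.

The starting point of the proof is known. A transport noise of high frequency
acts on large scales as an additional viscosity. This was proved for scalar
equations by Galeati \cite{Ga}, and was used by Flandoli and Luo \cite{FL} to
control the vorticity in three dimensions. Estimates of stochastic
convolutions were brought to this problem in \cite{FGL}. The closest earlier
result is due to Agresti \cite{Ag}. He proved that, with high probability,
\eqref{SNS} on the torus has global smooth solutions for a suitably chosen
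noise. A stirring field that becomes infinitely fine and strong at one instant
was used in \cite{HPZZ} to produce total dissipation. As far as we know, all
earlier well-posedness results for \eqref{SNS} in three dimensions, including
\cite{Ag} and the local theory in critical spaces \cite{AV1,AX}, concern data
for which \eqref{NS} is already locally well-posed. Conditional uniqueness was
extended to domains and jump noise in \cite{CG}. For forced equations,
non-uniqueness is known to survive a linear multiplicative noise \cite{HZZ}.

Two difficulties arise for data in $L_2$. First, the intensity, the frequency
and all subcritical norms of the solution diverge as $t\downarrow0$. We
therefore need an approximation by the equation with viscosity $1+\kappa_t$
that is quantitative in all these parameters. This is Proposition \ref{prop},
which is proved by a stopping time argument for three quadratic functionals.
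Second, the additional viscosity does not appear in \eqref{EI}, so it cannot be
used to compare our solution with an arbitrary Leray--Hopf solution. We show
instead that our solution is the sum of a function that is small in $L_3$ and a
function whose gradient is in $L_1([0,T],L_\infty)$. The second property
requires $\beta>1/5$.

The following notation is used. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for
the scalar product and the norm in $L_2=L_2(\bR^3)$, $\|\cdot\|_m$ for the norm
in $W^m_2$, and $|\cdot|_{L_p}$ for the norm in $L_p$. The divergence-free
fields in $L_2$ and in $W^1_2$ form the spaces $\cH$ and $\cV$, and $\cS$ is
the orthogonal projection onto $\cH$. Its symbol is
$\Pi(\xi)=I-\xi\otimes\xi/|\xi|^2$. The Fourier transform is unitary, and $P_K$
is the orthogonal projection onto the frequencies $|\xi|\le K$. Repeated
indices $k$ are summed. The letter $N$ denotes constants which, unless we say
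otherwise, depend only on the function $\gamma$ fixed below.

The filtered probability space $(\Omega,\cF,(\cF_t),P)$ is arbitrary. It
satisfies the usual conditions and carries independent $\cF_t$-Wiener processes
$w^1,w^2,\dots$. When a stopping time $\tau$ is infinite, $[0,\tau]$ means
$[0,\infty)$ and conditions in time are understood locally.

\section{Formulation of the main theorems}

Fix a real radial function $\gamma\in C_0^\infty(\bR^3)$, supported in
$\{1\le|\eta|\le2\}$, with $\int\gamma^2\,d\eta=5$. Let $G$ be the inverse
Fourier transform of $\gamma\Pi$, let $(e^k)$ be an orthonormal basis of
$L_2(\bR^3,\bR^3)$, and put $\psi^k=G*e^k$. These fields are real, smooth and
divergence-free, and by Parseval's identity
\begin{equation}\label{cov}
\sum_k\psi^k(x)\otimes\psi^k(y)
=\int e^{i\eta\cdot(x-y)}\gamma^2(\eta)\Pi(\eta)\,d\eta .
\end{equation}
We consider \eqref{SNS} with
$$
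\sigma^k_t(x)=\kappa_t^{1/2}\,\psi^k(\Lambda_tx).
$$
By \eqref{cov}, for all $x$,
\begin{equation}\label{size}
|\sigma_t(x)|^2:=\sum_k|\sigma^k_t(x)|^2=10\kappa_t,\qquad
\sum_k|D\sigma^k_t(x)|^2\le N\kappa_t\Lambda_t^2 .
\end{equation}

\begin{assumption}\label{ass1}
The processes $\kappa\ge0$ and $\Lambda>0$ are predictable, and
$\int_0^\infty\kappa_t\,dt<\infty$ (a.s.).
\end{assumption}

\begin{assumption}\label{ass2}
The initial velocity $u_0$ is $\cF_0$-measurable, with values in $\cH$.
\end{assumption}

These assumptions are in force throughout. The coefficients $\kappa$ and
$\Lambda$ are random only in Theorem \ref{thm2}\,(ii). Define
$$
B^k_tu=\cS(\sigma^k_t\cdot\nabla u),\qquad M_t=-\tfrac12B^k_tB^k_t .
$$
The operators $B^k_t$ are skew-symmetric on $\cH$. By Lemma \ref{lem noise}
below, $M_t$ is a Fourier multiplier comparable to $-\kappa_t\Delta$. The It\^o
form of \eqref{SNS} is
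\begin{equation}\label{eq}
du_t=\big(\Delta u_t-M_tu_t-\cS(u_t\cdot\nabla u_t)\big)\,dt+B^k_tu_t\,dw^k_t .
\end{equation}

\begin{definition}\label{def LH}
Let $\tau$ be a stopping time. An adapted, weakly continuous $\cH$-valued
process $u$ is a \emph{Leray--Hopf solution} on $[0,\tau]$ if almost surely
\eqref{EI} holds for all $t\in[0,\tau]$, and for every
$\varphi\in\cH\cap W^3_2$ almost surely
\begin{align}
(u_t,\varphi)=(u_0,\varphi)
&+\int_0^t\big[(u_r,\Delta\varphi-M_r\varphi)
+(u_r\cdot\nabla\varphi,u_r)\big]\,dr\nonumber\\
&-\int_0^t(u_r,B^k_r\varphi)\,dw^k_r,\qquad t\in[0,\tau].\label{weak}
\end{align}
It is a \emph{strong solution} if, in addition, equality holds in \eqref{EI}
and almost surely
$$
u\in C([0,\tau],\cH)\cap C((0,\tau],\cV)\cap L_{2,\rm loc}((0,\tau],W^2_2).
$$
\end{definition}

\begin{remark}
The integrals in \eqref{weak} converge because $\kappa$ is integrable; the size
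of $\Lambda$ is irrelevant here. Inequality \eqref{EI} is required only from
the initial time, and no local energy inequality is assumed.
\end{remark}

\begin{definition}\label{def WP}
Equation \eqref{eq} is \emph{well-posed up to} $\tau$ for the initial velocity
$u_0$ if $\tau>0$ (a.s.), there is a strong solution $u$ on $[0,\tau]$, and
every Leray--Hopf solution $\tilde u$ on any interval $[0,\tilde\tau]$ with
$\tilde u_0=u_0$ almost surely coincides with $u$ on
$[0,\tau\wedge\tilde\tau]$.
\end{definition}

\begin{theorem}\label{thm1}
Let $\beta\in(1/5,1)$, $A>0$, $L\ge1$, and
$$
\kappa_t=At^{-\beta}\mathbf 1_{t\le1},\qquad \Lambda_t=Lt^{-160}.
$$

(i) For every $u_0$ there is a stopping time $\tau$ up to which \eqref{eq} is
well-posed. Moreover, every Leray--Hopf solution $\tilde u$ on $[0,\tilde\tau]$,
with any initial velocity, almost surely satisfies
\begin{equation}\label{lip}
\|\tilde u_t-u_t\|\le2\|\tilde u_0-u_0\|,\qquad t\in[0,\tau\wedge\tilde\tau].
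\end{equation}

(ii) Given $R,\eps>0$, one can choose $A$ and $L$ so that, whenever
$\|u_0\|\le R$ (a.s.), equation \eqref{eq} is well-posed up to a stopping time
$\tau$ with $P(\tau=\infty)\ge1-\eps$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $q\in[2,10)$ and $\eps\in(0,1)$.

(i) For every $a\in\cH$ there are a neighbourhood $O$ of $a$ in $\cH$ and
non-random $\kappa$, $\Lambda$ satisfying
\begin{equation}\label{small}
\int_0^\infty\sup_x|\sigma_t(x)|^q\,dt\le\eps
\end{equation}
such that, whenever $u_0\in O$ (a.s.), equation \eqref{eq} is well-posed up to
a stopping time $\tau$ with $P(\tau=\infty)\ge1-\eps$.

(ii) For every $u_0$ there are predictable $\kappa$, $\Lambda$ satisfying
\eqref{small} almost surely such that \eqref{eq} has a Leray--Hopf solution $u$
on $[0,\infty)$ with which every Leray--Hopf solution starting from $u_0$
almost surely coincides. This solution is continuous in $\cH$ and satisfies
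\eqref{EI} with equality.
\end{theorem}

\begin{remark}
The solutions and stopping times constructed below are functionals of
$(u_0,w)$, and the probability space is arbitrary. Hence the theorems cover
martingale solutions and also give uniqueness in law. In Theorem
\ref{thm2}\,(ii), $\sigma$ is a given random coefficient, the same for all
competing solutions.
\end{remark}

\begin{remark}\label{rem limits}
The noise is not stationary in time: its correlation length tends to zero as
$t\downarrow0$, and this is essential for the proof. For a weak noise that does
not depend on $u_0$ we obtain only local uniqueness. The exponent $160$ is
chosen for convenience. The exponent $1/5$, and with it the bound $q<10$, comes
from scaling: the equations with viscosity $t^{-1/5}$ are invariant under
$u\mapsto\lambda^{3/2}u(\lambda^{5/2}t,\lambda x)$, which preserves the energy.
We do not prove that $1/5$ is optimal.
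\end{remark}

\section{Preliminaries}

Throughout this section $\kappa$ and $\Lambda$ are non-random. We begin with
the noise, omitting the time variable. The calculation of the limiting
viscosity in part (i) below goes back to \cite{FL}.

\begin{lemma}\label{lem noise}
(i) On $\cH$ the operator $M$ is a Fourier multiplier with a scalar symbol $m$,
and
$$
\tfrac56\kappa|\xi|^2\le m(\xi)\le\tfrac53\kappa|\xi|^2,\qquad
\big|m(\xi)-\kappa|\xi|^2\big|\le N\kappa\Lambda^{-1}|\xi|^3 .
$$

(ii) If $u\in\cV$ and $K\le\Lambda/2$, then
$$
\sum_k\|P_KB^ku\|^2\le N\kappa K^5\Lambda^{-3}\|u-P_{\Lambda/2}u\|^2 .
$$

(iii) If $u\in\cH\cap W^2_2$, then
\begin{gather*}
\sum_k\|DB^ku\|^2-2(MDu,Du)
\le\tfrac12\|D^2u\|^2+N(\kappa+\kappa^2)\Lambda^2\|Du\|^2,\\
\sum_k(Du,DB^ku)^2\le N\kappa\Lambda^2\|Du\|^4 .
\end{gather*}
\end{lemma}

\begin{proof}
Put $r(\xi,\eta)=\kappa\Lambda^{-3}\gamma^2(\eta/\Lambda)|\Pi(\eta)\xi|^2$.
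It vanishes unless $\Lambda\le|\eta|\le2\Lambda$, and
$\int r\,d\eta=\frac{10}3\kappa|\xi|^2$. By \eqref{cov}, for $u\in\cV$ and any
Borel function $\phi\ge0$,
\begin{equation}\label{key}
\sum_k\int\phi\,|\widehat{B^ku}|^2\,d\xi
=\iint\phi(\xi+\eta)\,r(\xi,\eta)\,|\Pi(\xi+\eta)\hat u(\xi)|^2\,d\eta\,d\xi .
\end{equation}

(i) The symmetric matrix $\int r\,\Pi(\xi)\Pi(\xi+\eta)\Pi(\xi)\,d\eta$
commutes with the rotations about $\xi$, so it is a multiple of $\Pi(\xi)$.
Taking its trace, and taking $\phi=1$ in \eqref{key}, we find that $M$ has the
symbol $m$ given by
$$
2m(\xi)=\int r(\xi,\eta)\,\tfrac12\big(1+\cos^2\angle(\xi,\xi+\eta)\big)\,d\eta .
$$
The first bounds follow. The last bound is then obvious for $|\xi|>\Lambda/2$.
For $|\xi|\le\Lambda/2$ we replace the angle with $\vartheta=\angle(\xi,\eta)$,
which changes the squared cosine by at most $N|\xi|/\Lambda$. The mean of
$\frac12\sin^2\vartheta\,(1+\cos^2\vartheta)$ over the sphere is $2/5$, so the
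new integral equals $2\kappa|\xi|^2$.

(ii) Take $\phi=\mathbf 1_{|\xi|\le K}$ in \eqref{key}. Where the integrand is
not zero we have $|\xi|\ge\Lambda/2$ and
$|\Pi(\eta)\xi|=|\Pi(\eta)(\xi+\eta)|\le K$. For fixed $\xi$, the variable
$\eta$ ranges over a ball of radius $K$. This gives (ii).

(iii) By \eqref{key}, the left-hand side of the first inequality equals
$$
\iint\big(|\xi+\eta|^2-|\xi|^2\big)\,r\,|\Pi(\xi+\eta)\hat u(\xi)|^2\,d\eta\,d\xi
\le N\kappa\int\big(\Lambda|\xi|^3+\Lambda^2|\xi|^2\big)|\hat u|^2\,d\xi ,
$$
and we apply Young's inequality. Since $\dv\sigma^k=0$, we have
$(Du,DB^ku)=\sum_i(D_iu,D_i\sigma^k\cdot\nabla u)$. The second inequality now
follows from Minkowski's inequality and \eqref{size}.
\end{proof}

\begin{lemma}\label{lem local}
Let $\kappa$ and $\kappa\Lambda^2$ be bounded on $[s,\infty)$, and let $u_s$ be
an $\cF_s$-measurable random variable in $\cV$. Then \eqref{eq} has a solution
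$$
u\in C([s,\zeta),\cV)\cap L_{2,\rm loc}([s,\zeta),W^2_2)\quad(a.s.)
$$
starting from $u_s$, where $\zeta>s$ is a stopping time such that
$\sup_{t<\zeta}\|Du_t\|=\infty$ almost surely on $\{\zeta<\infty\}$. It
satisfies $\|u_t\|^2+2\int_s^t\|Du_r\|^2dr=\|u_s\|^2$. Furthermore,
$d\|Du_t\|^2=b_t\,dt+d\frm_t$ with a local martingale $\frm$, where
\begin{equation}\label{H1}
\begin{gathered}
b\le-\|D^2u\|^2+N(\kappa+\kappa^2)\Lambda^2\|Du\|^2+N\|Du\|^6,\\
d\langle\frm\rangle\le N\kappa\Lambda^2\|Du\|^4\,dt .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We use \cite[Theorem 3.3]{AV2} in the following special case. Let
$V\subset H\subset V^*$ be a Gelfand triple of Hilbert spaces. Consider an
equation whose linear part is bounded and coercive, and whose nonlinear part is
given by a bounded bilinear map from $[V^*,V]_{3/4}\times[V^*,V]_{3/4}$ to
$V^*$. Then for any initial value in $H$ there is a maximal solution in
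$C([s,\zeta),H)\cap L_{2,\rm loc}([s,\zeta),V)$, and
$$
\sup_{t<\zeta}|u_t|_H^2+\int_s^\zeta|u_t|_V^2\,dt=\infty
\quad\text{a.s. on }\{\zeta<\infty\}.
$$
Take $V=\cH\cap W^2_2$, $H=\cV$ and $V^*=\cH$. Boundedness and coercivity
follow from Lemma \ref{lem noise}\,(i) and (iii), and
$\|u\cdot\nabla v\|\le N\|u\|_1\|v\|_{3/2}$. So the theorem applies.

It\^o's formula gives the energy equality, because $(B^ku,u)=0$ and
$\sum_k\|B^ku\|^2=2(Mu,u)$. It also gives \eqref{H1}, by Lemma
\ref{lem noise}\,(iii) and the bound
$|(u\cdot\nabla u,\Delta u)|\le N\|Du\|^{3/2}\|D^2u\|^{3/2}$. Finally, stop $u$
when $\|Du\|$ reaches a given level and take expectations in \eqref{H1}. This
shows that $\int_s^\zeta\|D^2u\|^2dt$ is almost surely finite on the event
where $\zeta$ and $\sup_{t<\zeta}\|Du_t\|$ are finite. Hence that event is
null.
\end{proof}

By Kato's theorem \cite{Ka}, there is $c_0>0$ such that \eqref{NS} has a global
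strong solution whenever $u_0\in\cV$ and $|u_0|_{L_3}\le c_0$. Decreasing
$c_0$, we may also assume that
\begin{equation}\label{c0}
|(y\cdot\nabla y,v)|\le\|Dy\|^2\quad\text{for } y\in\cV,\ |v|_{L_3}\le c_0 .
\end{equation}
The next lemma is the classical argument of \cite{Se}. The noise drops out of
it.

\begin{lemma}\label{lem rel}
Let $u$ be as in Lemma \ref{lem local}. Let $\tilde u$ be an adapted, weakly
continuous $\cH$-valued process which satisfies \eqref{eq} in the weak sense on
$[s,\tilde\tau]$, and suppose that
$\|\tilde u_t\|^2+2\int_s^t\|D\tilde u_r\|^2dr\le\cE$ on this interval for some
random variable $\cE$. Put $\cD=\cE-2(\tilde u_s,u_s)+\|u_s\|^2$. Then almost
surely, for $t\in[s,\tilde\tau]$ with $t<\zeta$,
\begin{equation}\label{rel1}
\|\tilde u_t-u_t\|^2\le\cD\exp\Big(N\int_s^t\|Du_r\|^4\,dr\Big).
\end{equation}
If $u=U+v$ with $|v|_{L_3}\le c_0$ on $[s,t]$, then also
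\begin{equation}\label{rel2}
\|\tilde u_t-u_t\|^2\le\cD\exp\Big(2\int_s^t|DU_r|_{L_\infty}\,dr\Big).
\end{equation}
\end{lemma}

\begin{proof}
Put $y=\tilde u-u$. The process $P_n\tilde u$ is a continuous $\cH$-valued
semimartingale. Apply It\^o's formula to $(P_n\tilde u,u)$ and let
$n\to\infty$. All terms converge by dominated convergence, since $u$ is
continuous in $\cV$ and $\tilde u$ is square integrable in $\cV$. In the limit
the integrand of the stochastic integral is
$(B^k\tilde u,u)+(\tilde u,B^ku)=0$, and the It\^o term
$(B^k\tilde u,B^ku)$ cancels $-2(M\tilde u,u)$. Thus
$$
(\tilde u_t,u_t)=(\tilde u_s,u_s)-2\int_s^t(D\tilde u,Du)\,dr
+\int_s^t(y\cdot\nabla u,y)\,dr .
$$
Together with the two energy relations, this gives
$$
\|y_t\|^2+2\int_s^t\|Dy\|^2\,dr\le\cD-2\int_s^t(y\cdot\nabla u,y)\,dr .
$$
We have $|(y\cdot\nabla u,y)|\le\|Dy\|^2+N\|Du\|^4\|y\|^2$. In the second case,
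\eqref{c0} and integration by parts give
$|(y\cdot\nabla u,y)|\le\|Dy\|^2+|DU|_{L_\infty}\|y\|^2$. It remains to use
Gronwall's lemma.
\end{proof}

\begin{lemma}\label{lem barrier}
Let $\tau\ge s$ be a bounded stopping time. Let $Y$ be a continuous process on
$[s,\tau]$ with $Y_s\le1/2$ and $dY=b\,dt+d\frm$, where $\frm$ is a local
martingale with $d\langle\frm\rangle=c\,dt$. Suppose that
$$
b_t\le-\lambda_t,\qquad c_t\le\chi_t\lambda_t\qquad\text{whenever } Y_t>1/2,
$$
with non-random $\lambda,\chi\ge0$. Then for every integer $n\ge3$
$$
P(\tau\le t,\ Y_\tau=1)\le N(n)\int_s^t\lambda_r\chi_r^{n-1}\,dr .
$$
\end{lemma}

\begin{proof}
Let $x=(Y-1/2)_+$. By It\^o's formula, the drift of $x^n$ is at most
$$
n\lambda x^{n-2}\big(\tfrac{n-1}2\chi-x\big)\le N(n)\lambda\chi^{n-1}.
$$
Localisation and Fatou's lemma give
$Ex^n_{t\wedge\tau}\le N(n)\int_s^t\lambda\chi^{n-1}dr$, and we conclude by
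Chebyshev's inequality.
\end{proof}

Finally we consider the \emph{averaged equation}
\begin{equation}\label{av}
\partial_tU=\nu_t\Delta U-\cS(U\cdot\nabla U),\qquad \nu_t=1+\kappa_t ,
\end{equation}
and put $\theta_t=\int_0^t\nu_r\,dr$. The following lemma is proved by Kato's
method \cite{Ka}.

\begin{lemma}\label{lem av}
Let $\kappa_t=At^{-\beta}$ on $(0,T]$, where $\beta\in(1/5,1)$, and put
$\alpha=A^{-5/4}T^{(5\beta-1)/4}$. There is an absolute constant $c_1>0$ with
the following property. If $R\alpha\le c_1$, then for each $a\in\cH$ with
$\|a\|\le R$ equation \eqref{av} has a solution $U=U(a)\in C([0,T],\cH)$ with
$U_0=a$ such that
\begin{gather}
\|D^lU_t\|\le NR\,\theta_t^{-l/2},\qquad l=0,1,2,3,\label{U1}\\
|U_t|_{L_\infty}\le NR\alpha\Big(\frac{\nu_t}t\Big)^{1/2},\qquad
\int_0^T|DU_t|_{L_\infty}\,dt\le\frac{NR\alpha}{5\beta-1}.\label{U2}
\end{gather}
For each $t>0$ the map $a\mapsto U_t(a)$ is Lipschitz from this ball into
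$W^3_2$.
\end{lemma}

\begin{proof}
Use $\theta$ as the time variable, and write $V_\theta=U_t$ and
$\mu(\theta)=1/\nu_t$. The equation becomes
$V_\theta=e^{\theta\Delta}a+\cB(V,V)_\theta$, where
$$
\cB(V,W)_\theta=-\int_0^\theta e^{(\theta-r)\Delta}\mu(r)\,
\cS\dv(V_r\otimes W_r)\,dr .
$$
With suprema taken over $(0,\theta_T]$, set
$$
|V|_X=\sum_{l=0}^3\sup\theta^{l/2}\|D^lV_\theta\|,\qquad
[V]=\sup\mu(\theta)\theta^{1/2}|V_\theta|_{L_\infty}.
$$
The product inequality
$\|D^l(V\otimes W)\|\le N(|V|_{L_\infty}\|D^lW\|+|W|_{L_\infty}\|D^lV\|)$ gives
$$
\mu(r)\|D^l(V_r\otimes W_r)\|\le Nr^{-(l+1)/2}\big([V]|W|_X+[W]|V|_X\big).
$$
To estimate $D^l\cB(V,W)_\theta$, put all $l+1$ derivatives on the heat kernel
when $r<\theta/2$, and only one when $r>\theta/2$. This yields
\begin{equation}\label{bil}
|\cB(V,W)|_X\le N\big([V]|W|_X+[W]|V|_X\big).
\end{equation}
By the Gagliardo--Nirenberg inequalities,
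\begin{equation}\label{GN}
|V_\theta|_{L_\infty}\le N\theta^{-3/4}|V|_X,\qquad
|DV_\theta|_{L_\infty}\le N\theta^{-5/4}|V|_X .
\end{equation}
Since $\theta_t\ge t\nu_t\ge At^{1-\beta}$, we have
$\mu(\theta_t)\theta_t^{-1/4}\le(t\nu_t^5)^{-1/4}\le\alpha$. Hence
$[V]\le N\alpha|V|_X$. For small $c_1$ the contraction principle now gives a
solution with $|V|_X\le NR$, which depends Lipschitz continuously on $a$ in the
norm $|\cdot|_X$. This proves \eqref{U1}, and \eqref{U2} follows from
\eqref{GN}.

Continuity in $\cH$ for $t>0$ follows from the equation. To prove it at $0$,
note that
\begin{equation}\label{cont}
\|\cB(V,V)_\theta\|\le N[V]\sup_{r\le\theta}\|V_r-a\|
+N\sup_{r\le\theta}\|\mu(r)r^{1/2}V_r\otimes a\| .
\end{equation}
The functions $\mu(r)r^{1/2}V_r$ are bounded in $L_\infty$ and tend to zero in
$L_2$ as $r\downarrow0$. So the last term tends to zero with $\theta$. If
$N[V]\le1/2$, it follows that $\limsup_{\theta\downarrow0}\|V_\theta-a\|=0$.
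\end{proof}

\section{Solutions close to the averaged flow}

In the next assumption, $\rho_*\ge2$ is a large constant and $c_*$ is a small
positive constant. They depend only on $\gamma$ and are fixed in the proof of
Proposition \ref{prop}.

\begin{assumption}\label{ass3}
On an interval $(0,T]$ the functions $\kappa$ and $\Lambda$ are non-random, and
$\Lambda=\rho^{40}$ with a nonincreasing $\rho\in C^1((0,T])$. There is an
$\cF_0$-measurable solution $U\in C([0,T],\cH)$ of \eqref{av} with $U_0=u_0$
such that, almost surely, for all $t\in(0,T]$,
\begin{gather}
\rho_*+T+t^{-1}+\kappa_t^2+\|U_t\|_3^2+|\rho'_t|/\rho_t\le\rho_t,\label{A1}\\
\int_0^t(\theta_t-\theta_r)^{-1/2}|U_r|_{L_\infty}\,\rho_r^{-21}\,dr
\le c_*\rho_t^{-21},\label{A2}\\
\Gamma_t:=\exp\int_t^T|DU_r|_{L_\infty}\,dr\le N_1/t ,\label{A3}
\end{gather}
where $N_1$ is some constant.
\end{assumption}

\begin{remark}\label{rem A2}
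Suppose that on $(0,t_1]$ we have $\kappa_t=At^{-\beta}$ with $\beta\in[0,1)$,
that $t\rho_t$ is nonincreasing, and that
$|U_t|_{L_\infty}\le\frac12c_*(\nu_t/t)^{1/2}$. Then \eqref{A2} holds for
$t\le t_1$. Indeed, for $r<t$,
$$
\theta_t-\theta_r\ge\nu_t(t-r),\qquad \nu_r\le\nu_t\,t/r,\qquad
\rho_r^{-21}\le\rho_t^{-21}\,r/t .
$$
So the integrand in \eqref{A2} is at most
$\frac12c_*\rho_t^{-21}t^{-1/2}(t-r)^{-1/2}$.
\end{remark}

\begin{proposition}\label{prop}
Let Assumption \ref{ass3} hold. Then there are a stopping time $\tau\in(0,T]$
and a strong solution $u$ of \eqref{eq} on $[0,\tau]$ such that
\begin{equation}\label{prob}
P(\tau<t)\le N\int_0^t\rho_r^{-2}\,dr,\qquad t\le T,
\end{equation}
and, on $(0,\tau]$,
\begin{equation}\label{bounds}
\|u-U\|\le\rho^{-21},\qquad\|Du\|^2\le\rho^{40},\qquad|u-U|_{L_3}\le c_0/2 .
\end{equation}
For every Leray--Hopf solution $\tilde u$ on $[0,\tilde\tau]$, with any initial
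velocity, and for every $s>0$, almost surely
\begin{equation}\label{stab}
\|\tilde u_t-u_t\|^2\le\Gamma_s^2\big(\|\tilde u_0\|^2-2(\tilde u_s,u_s)
+\|u_s\|^2\big),\qquad s\le t\le\tau\wedge\tilde\tau .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\kappa=0$ after time $T$. Put
$$
\eps_t=\rho_t^{-21},\qquad K_t=\rho_t^{23}.
$$
Then $\eps$ is nondecreasing and $K$ is nonincreasing. By \eqref{A1}, both
$\kappa$ and $\|U\|_3$ are at most $\rho^{1/2}$. We take $\rho_*$ large without
further comment.

\emph{Step 1. Approximating solutions.} Fix $s\in(0,T)$. Let $u^s$ be the
solution from Lemma \ref{lem local} with $u^s_s=U_s$, let $\zeta$ be its
lifetime, and put $v=u^s-U$. Then $v_s=0$ and
\begin{equation}\label{v}
dv=(\Delta v-Mv-\cS\dv F+g)\,dt+B^ku^s\,dw^k,
\end{equation}
where
$$
F=U\otimes v+v\otimes U+v\otimes v,\qquad g=-(M+\kappa\Delta)U .
$$
By Lemma \ref{lem noise}\,(i), $\|g\|\le N\rho^{-39}$. Let $S_{t,r}$ be the
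Fourier multiplier with symbol
\begin{equation}\label{S}
\exp\Big(-\int_r^t\big(|\xi|^2+m_{r'}(\xi)\big)\,dr'\Big)
\le\exp\big(-\tfrac56|\xi|^2(\theta_t-\theta_r)\big),
\end{equation}
and define
$$
z_t=\int_s^tS_{t,r}P_{K_r}B^k_ru^s_r\,dw^k_r .
$$
The frequencies of $z$ are bounded by $K_s$, so $z$ is a continuous
$\cH$-valued semimartingale. Consider the three processes
$$
Y^1=\eps^{-2}\|v\|^2,\qquad Y^2=\Lambda^{-1}\|Du^s\|^2,\qquad
Y^3=16\,\eps^{-2}\|z\|^2 .
$$
They are less than $1/2$ at time $s$. Let $\tau_s$ be the minimum of $T$ and
the first time at which one of them equals $1$. By Lemma \ref{lem local},
$\tau_s<\zeta$. In Steps 2--4 all estimates are made on $[s,\tau_s]$. There we
have
\begin{equation}\label{L3}
|v|_{L_3}^2\le N\|v\|\,\|Dv\|\le N\rho^{-1}\le c_0^2/4 .
\end{equation}

\emph{Step 2. Low frequencies.} We have
$\|u^s-P_{\Lambda/2}u^s\|\le\eps+2\Lambda^{-1}\|DU\|\le2\eps$. By It\^o's
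formula, Lemma \ref{lem noise}\,(ii) and the monotonicity of $\eps$, the drift
of $Y^3$ is at most $N\kappa K^5\Lambda^{-3}\le N\rho^{-4}$. Therefore
\begin{equation}\label{P3}
P(\tau_s\le t,\ Y^3_{\tau_s}=1)\le EY^3_{t\wedge\tau_s}
\le N\int_s^t\rho_r^{-4}\,dr .
\end{equation}

Since $K_t\le K_r$ for $r\le t$, Duhamel's formula for \eqref{v} gives
$$
P_{K_t}v_t=P_{K_t}z_t+P_{K_t}\int_s^tS_{t,r}(g_r-\cS\dv F_r)\,dr .
$$
The norm of the first term is at most $\eps_t/4$. The contribution of $g$ is at
most $NT\rho_t^{-39}\le N\rho_t^{-38}$. By \eqref{S} and \eqref{A2}, the
contribution of $U\otimes v+v\otimes U$ is at most
$$
N\int_s^t(\theta_t-\theta_r)^{-1/2}|U_r|_{L_\infty}\,\eps_r\,dr\le Nc_*\eps_t .
$$
We fix $c_*$ so that $Nc_*\le1/8$ here. Finally, the Fourier transform of
$v_r\otimes v_r$ is bounded by $\eps_r^2\le\eps_t^2$, and
$\int_s^t|\xi|e^{-|\xi|^2(t-r)}dr\le|\xi|^{-1}$. So the contribution of
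$v\otimes v$ is at most
$$
N\eps_t^2\Big(\int_{|\xi|\le K_t}|\xi|^{-2}\,d\xi\Big)^{1/2}
\le NK_t^{1/2}\eps_t^2\le N\rho_t^{-9}\eps_t .
$$
Altogether,
\begin{equation}\label{low}
\|P_{K_t}v_t\|\le\eps_t/2 .
\end{equation}

\emph{Step 3. The energy of $v$.} We have
$$
\sum_k\|B^ku^s\|^2=2(Mv,v)+4(MU,v)+2(MU,U)
$$
and $(\dv F,v)=(v\cdot\nabla U,v)$. Hence, by \eqref{v}, the drift of $\|v\|^2$
equals
$$
-2\|Dv\|^2-2(v\cdot\nabla U,v)+2(g,v)+4(MU,v)+2(MU,U)
\le-2\|Dv\|^2+N\rho^2 .
$$
Its martingale part is $2\int(v,B^kU)\,dw^k$, whose quadratic variation grows
at a rate at most $8\|v\|^2(MU,U)\le N\eps^2\rho^2$.

If $Y^1>1/2$, then by \eqref{low}
$$
\|Dv\|^2\ge K^2\big(\|v\|^2-\|P_Kv\|^2\big)\ge K^2\eps^2/4 .
$$
As $\eps^{-2}$ is nonincreasing, the drift of $Y^1$ is then at most
$$
-\tfrac12\rho^{46}+N\rho^{44}\le-\tfrac14\rho^{46}.
$$
The quadratic variation of $Y^1$ grows at a rate at most $N\rho^{44}$. Lemma
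\ref{lem barrier}, with $\lambda=\rho^{46}/4$, $\chi=N\rho^{-2}$ and $n=25$,
gives
\begin{equation}\label{P1}
P(\tau_s\le t,\ Y^1_{\tau_s}=1)\le N\int_s^t\rho_r^{-2}\,dr .
\end{equation}

\emph{Step 4. The gradient of $u^s$.} Since $\|Du^s\|^2\le\Lambda$, it follows
from \eqref{H1} that the drift of $Y^2$ is at most
$$
-\Lambda^{-1}\|D^2u^s\|^2+N\rho\Lambda^2+40|\rho'|/\rho
\le-\Lambda^{-1}\|D^2u^s\|^2+N\rho^{81}.
$$
The quadratic variation of $Y^2$ grows at a rate at most
$N\kappa\Lambda^2\le N\rho^{81}$. If $Y^2>1/2$, then
$$
\tfrac12\Lambda<\|Du^s\|^2=(Du^s,DU)-(\Delta u^s,v)
\le(\Lambda\rho)^{1/2}+\eps\|D^2u^s\| .
$$
Hence $\|D^2u^s\|\ge\Lambda/(4\eps)$, and the drift is at most
$$
-\tfrac1{16}\rho^{82}+N\rho^{81}\le-\tfrac1{32}\rho^{82}.
$$
Lemma \ref{lem barrier}, with $\lambda=\rho^{82}/32$, $\chi=N\rho^{-1}$ and
$n=85$, gives \eqref{P1} with $Y^2$ in place of $Y^1$. Together with \eqref{P3}
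and \eqref{P1}, this proves that
\begin{equation}\label{Ps}
P(\tau_s<t)\le N\int_0^t\rho_r^{-2}\,dr,\qquad t\le T,
\end{equation}
with $N$ independent of $s$.

\emph{Step 5. The limit $s\downarrow0$.} Write $u^n$ and $\tau_n$ for the
objects corresponding to $s=s_n=2^{-n}T$, and set $u^n=U$ on $[0,s_n]$. Let
$n<l$. On $[0,s_n\wedge\tau_l]$ we have $\|u^l-u^n\|\le\eps_{s_n}$. After time
$s_n$ we use \eqref{L3} and \eqref{rel2} with $\cE=\|u^l_{s_n}\|^2$. By
\eqref{A1} and \eqref{A3} we obtain
\begin{equation}\label{cauchy}
\sup_{t\le\tau_n\wedge\tau_l}\|u^l_t-u^n_t\|\le\Gamma_{s_n}\eps_{s_n}
\le N_1s_n^{20}.
\end{equation}

Put $\tau=\limsup_n\tau_n$. This is a stopping time. It satisfies \eqref{prob}
by \eqref{Ps} and Fatou's lemma, and so $\tau>0$ (a.s.). If $t<\tau$, then
$\tau_n>t$ for infinitely many $n$. By \eqref{cauchy}, along these $n$ the
functions $u^n$ converge in $C([0,t],\cH)$. This defines an adapted process $u$
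on $[0,\tau)$. It is continuous in $\cH$, starts from $u_0$, and satisfies
\eqref{bounds} by lower semicontinuity.

Fix $s>0$, and let $u'$ be the solution from Lemma \ref{lem local} starting at
time $s$ from $u_s\mathbf 1_{\tau>s}$. Denote its lifetime by $\zeta'$. Apply
\eqref{rel1} to $u'$ and $u^n$, with $\cE=\|u^n_s\|^2$. On $\{\tau>s\}$ we have
$\cD=\|u^n_s-u_s\|^2$, so $u=u'$ on $[s,\tau\wedge\zeta')$. On this interval
$\|Du\|^2\le\Lambda_s$, and therefore $\zeta'>\tau$.

Thus $u$ extends to $[0,\tau]$ and has the regularity required in Definition
\ref{def LH}. It satisfies \eqref{eq} and the energy equality on $[s,\tau]$ for
every $s>0$. Since $u$ is continuous in $\cH$ and $\kappa$ is integrable, we
can let $s\downarrow0$ in both relations. Hence $u$ is a strong solution on
$[0,\tau]$. Finally, \eqref{stab} is \eqref{rel2} with
$\cE=\|\tilde u_0\|^2$.
\end{proof}

\begin{corollary}\label{cor}
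Let Assumption \ref{ass3} hold, and let $u$ and $\tau$ be as in Proposition
\ref{prop}.

(i) If $\Gamma_0:=\lim_{s\downarrow0}\Gamma_s<\infty$, then for every
Leray--Hopf solution $\tilde u$, almost surely
$$
\|\tilde u_t-u_t\|\le\Gamma_0\|\tilde u_0-u_0\|,\qquad t\le\tau\wedge\tilde\tau .
$$
In particular, \eqref{eq} is well-posed up to $\tau$.

(ii) Suppose that \eqref{eq} is well-posed up to $\tau$, that $\kappa=0$ after
time $T$, and that $|U_T|_{L_3}\le c_0/2$. Then \eqref{eq} is well-posed up to
a stopping time $\tau'$ with $P(\tau'=\infty)\ge1-N/\rho_T$.
\end{corollary}

\begin{proof}
(i) Let $s\downarrow0$ in \eqref{stab} along a sequence. Since $\tilde u$ is
weakly continuous and $u$ is strongly continuous, the expression in brackets
tends to $\|\tilde u_0-u_0\|^2$.

(ii) Put $\tau'=\tau$ if $\tau<T$, and $\tau'=\infty$ otherwise. By
\eqref{prob} and \eqref{A1},
$P(\tau<T)\le NT\rho_T^{-2}\le N/\rho_T$. On $\{\tau=T\}$ we have $u_T\in\cV$
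and $|u_T|_{L_3}\le c_0$, so $u$ continues as a global strong solution of
\eqref{NS}.

Let $\tilde u$ be a Leray--Hopf solution starting from $u_0$. It equals $u$ up
to time $\tau\wedge\tilde\tau$. On $\{\tau=T\le\tilde\tau\}$, subtracting the
energy equality for $u$ on $[0,T]$ from \eqref{EI} shows that $\tilde u$
satisfies the energy inequality from time $T$. Then \eqref{rel1}, with $s=T$
and $\cD=0$, gives $\tilde u=u$ after time $T$ as well.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
Here $\rho_t=L^{1/40}t^{-4}$.

(i) Suppose first that $\|u_0\|\le R$. The number $\alpha$ in Lemma
\ref{lem av} tends to zero with $T$, because $\beta>1/5$. So for small $T\le1$
the lemma gives an $\cF_0$-measurable solution $U=U(u_0)$ of \eqref{av} with
$$
\|U_t\|_3^2\le NR^2t^{-3},\qquad
|U_t|_{L_\infty}\le\tfrac12c_*(\nu_t/t)^{1/2},\qquad \Gamma_0\le2 .
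$$
Then \eqref{A3} holds, and \eqref{A2} holds by Remark \ref{rem A2}. The
left-hand side of \eqref{A1} is $O(t^{-3})$, so \eqref{A1} holds once $T$ is
small enough. Corollary \ref{cor}\,(i) gives well-posedness and \eqref{lip}.

For a general $u_0$, apply this to $u_0\mathbf 1_{\Omega_n}$, where
$\Omega_n=\{n-1\le\|u_0\|<n\}\in\cF_0$, and use the resulting solution and
stopping time on $\Omega_n$.

(ii) Take $T=1$, so that $\alpha=A^{-5/4}$. For large $A$, Lemma \ref{lem av}
applies and the three bounds displayed above hold on $(0,1]$. By \eqref{U1} we
also have
$$
|U_1|_{L_3}\le N\|U_1\|^{1/2}\|DU_1\|^{1/2}\le NRA^{-1/4}\le c_0/2 .
$$
With $A$ fixed, \eqref{A1} holds for all large $L$. By Corollary \ref{cor},
\eqref{eq} is well-posed up to a stopping time which is infinite with
probability at least $1-NL^{-1/40}$.
\end{proof}

\begin{remark}
Let $\beta>1/3$ and $\|u_0\|\le R$. By \eqref{GN},
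$\int_0^T|U_t|^2_{L_\infty}dt$ is bounded by a constant, and by \eqref{L3} the
function $u-U$ is small in $L_3$. Thus, up to $\tau$, \emph{every} Leray--Hopf
solution is admissible in the sense of \cite{GK}, with a small Morrey part. The
hypothesis on the solutions made in \cite{GK} becomes a consequence of the
equation.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm2}]
(i) Put $p=q/2<5$ and $R=\|a\|+1$, and fix $\beta\in(1/5,1/p)$. By
\eqref{size}, condition \eqref{small} means that
$\int(10\kappa_t)^pdt\le\eps$. Let $\kappa_t=t^{-\beta}$ on $(0,t_1]$. We take
$t_1$ so small that $\int_0^{t_1}(10\kappa_t)^pdt\le\eps/2$, that Lemma
\ref{lem av} applies on $(0,t_1]$, and that the bound on $|U_t|_{L_\infty}$ in
Remark \ref{rem A2} holds for all data of norm at most $R$.

We now continue $U=U(a)$ beyond $t_1$, switching the noise on only when
$Z(t):=\|DU_t\|^2$ is large. This imitates the modified equations of
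Ladyzhenskaya \cite{La}, in which the viscosity depends on $\|DU\|$. Put
$R_1=\|U_{t_1}\|+1$. For any bounded $\kappa\ge0$, as long as $U$ is a strong
solution of \eqref{av}, the usual energy estimates give
\begin{gather}
\|U_t\|^2+2\int_{t_1}^t\nu_rZ(r)\,dr\le R_1^2,\label{Z1}\\
Z'\le\big(N_0(R_1^2Z)^{1/4}-2\nu\big)\|D^2U\|^2,\qquad Z'\le N_0Z^3,\label{Z2}
\end{gather}
with an absolute constant $N_0$. For the first inequality in \eqref{Z2} we use
$|(U\cdot\nabla U,\Delta U)|\le N|U|_{L_3}\|D^2U\|^2$.

Take $H>Z(t_1)$ and put $\bar\kappa=N_0(2R_1^2H)^{1/4}$. Set $\kappa=0$ until
$Z$ reaches $2H$, then $\kappa=\bar\kappa$ until $Z$ falls to $H$, then
$\kappa=0$ again, and so on. By \eqref{Z2}, $Z$ does not increase while
$\kappa=\bar\kappa$. Hence $Z\le2H$ at all times. Again by \eqref{Z2}, each
passage from $H$ to $2H$ takes a time at least $(8N_0H^2)^{-1}$. So by
\eqref{Z1} there are only finitely many switchings. It follows that $U$ exists
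for all times and stays in $W^3_2$.

Since $Z\ge H$ whenever $\kappa=\bar\kappa$, inequality \eqref{Z1} gives
$$
\int_{t_1}^\infty\kappa_t^p\,dt\le\bar\kappa^{p-1}\frac{R_1^2}{2H}
=N(p,R_1)\,H^{(p-5)/4}.
$$
We fix $H$ so large that \eqref{small} holds. The function
$|U_t|_{L_3}^4\le NR_1^2Z(t)$ is integrable on $(t_1,\infty)$. So there is
$T>t_1$ such that $\kappa=0$ after time $T$ and $|U_T|_{L_3}\le c_0/4$.

From now on $\kappa$ is fixed. By Lemma \ref{lem av}, $U_{t_1}(b)$ depends
continuously in $W^3_2$ on $b\in\cH$. On $[t_1,T]$ the viscosity is piecewise
constant, and strong solutions depend continuously on their data in $W^3_2$.
Hence $a$ has a neighbourhood $O$, contained in the ball of radius $R$, with
the following properties. For $b\in O$ the solution $U(b)$ exists on $[0,T]$,
depends continuously on $b$, and satisfies $|U_T(b)|_{L_3}\le c_0/2$. Moreover,
$$
t^3\|U_t(b)\|_3^2+t|U_t(b)|_{L_\infty}+\Gamma_0\le N_2,\qquad t\in(0,T],
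$$
with a constant $N_2$ independent of $b$.

Take $\rho_t=Lt^{-4}e^{-\lambda t}$ and $\Lambda=\rho^{40}$. For $t\le t_1$
condition \eqref{A2} holds by Remark \ref{rem A2}. For $t>t_1$ we use
$\theta_t-\theta_r\ge t-r$ and
$\rho_r^{-21}\le\rho_t^{-21}(r/t)e^{-\lambda(t-r)}$. The left-hand side of
\eqref{A2} is then at most
$$
N_2t_1^{-1}\rho_t^{-21}\int_0^t(t-r)^{-1/2}e^{-\lambda(t-r)}\,dr
\le N_2t_1^{-1}(\pi/\lambda)^{1/2}\rho_t^{-21}.
$$
We fix $\lambda$ so large that \eqref{A2} holds. Then we fix $L$ so large that
\eqref{A1} holds and $N/\rho_T\le\eps$. Corollary \ref{cor} proves (i).

(ii) For $i\ge0$ put $\eps_i=2^{-i-1}\eps$. By part (i) and the separability of
$\cH$, we can cover $\cH$ by open sets $O_{ij}$, $j\ge1$, for which the
conclusion of (i) holds with $\eps_i$ in place of $\eps$ and with some
non-random $\kappa^{ij}$, $\Lambda^{ij}$.

Put $\tau_0=0$. Suppose that the coefficients and a solution $u$ have been
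defined up to a stopping time $\tau_i$, and that $u$ is continuous in $\cH$ and
satisfies the energy equality. Let $\Omega_{ij}\in\cF_{\tau_i}$ be the event
that $\tau_i<\infty$ and $j$ is the least index with $u_{\tau_i}\in O_{ij}$. If
$P(\Omega_{ij})>0$, apply part (i) under the measure $P(\,\cdot\,|\Omega_{ij})$,
with the filtration $(\cF_{\tau_i+t})$, the Wiener processes
$w^k_{\tau_i+t}-w^k_{\tau_i}$ and the initial velocity $u_{\tau_i}$. We obtain a
strong solution up to a stopping time $\tau^{ij}$.

On $\Omega_{ij}$ put $\tau_{i+1}=\tau_i+\tau^{ij}$ and
$$
\kappa_t=\kappa^{ij}_{t-\tau_i},\qquad\Lambda_t=\Lambda^{ij}_{t-\tau_i},
\qquad t\in(\tau_i,\tau_{i+1}],
$$
and continue $u$ by the solution just obtained. Put $\tau_{i+1}=\infty$ if
$\tau_i=\infty$. Since $P(\tau_{i+1}<\infty)\le\eps_i$, almost surely
$\tau_i=\infty$ for some $i$. Thus $\kappa$, $\Lambda$ and $u$ are defined for
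all times. The coefficients are predictable and satisfy Assumption \ref{ass1},
and \eqref{small} holds because $\sum_i\eps_i=\eps$.

Let $\tilde u$ be a Leray--Hopf solution on $[0,\tilde\tau]$ starting from
$u_0$, and suppose that $\tilde u=u$ up to time $\tau_i\wedge\tilde\tau$. On
$\Omega_{ij}\cap\{\tilde\tau\ge\tau_i\}$, subtract from \eqref{EI} the energy
equality for $u$ on $[0,\tau_i]$. We see that $\tilde u_{\tau_i+t}$ is a
Leray--Hopf solution of the equation with coefficients $\kappa^{ij}$,
$\Lambda^{ij}$ for $t\le\tilde\tau\wedge\tau_{i+1}-\tau_i$. By part (i),
$\tilde u=u$ up to time $\tau_{i+1}\wedge\tilde\tau$. Induction on $i$
completes the proof.
\end{proof}

\section{On uniqueness by a bounded noise}

In Theorems \ref{thm1} and \ref{thm2} the intensity is unbounded near $t=0$.
For critical data this can be avoided, so that $\sigma$ is bounded, as it is in
\cite{GK}. Recall that $BMO^{-1}$ is the space of divergences of $BMO$ fields
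\cite{KT}.

\begin{theorem}\label{thm3}
Let $R,\eps>0$ and $\delta\in(0,1]$. There are constants $A=A(R,\delta)$ and
$L=L(R,\delta,\eps)$ such that the following holds for
$$
\kappa_t=A\,\mathbf 1_{t\le1},\qquad\Lambda_t=Lt^{-160}.
$$
If $u_0\in\cH$ is non-random and $\|u_0\|_\delta+|u_0|_{BMO^{-1}}\le R$, then
\eqref{eq} is well-posed up to a stopping time $\tau$ with
$P(\tau=\infty)\ge1-\eps$.
\end{theorem}

\begin{remark}
The theorem applies to every compactly supported $u_0\in\cH$ with
$|x||u_0(x)|+|x|^2|Du_0(x)|$ bounded. Such a field belongs to $W^\delta_2$ for
$\delta<1/2$, and to the weak $L_3$ space, which is contained in $BMO^{-1}$.
Data of this kind are used in \cite{JS,HWY}. Their critical norm need not be
small compared with the viscosity.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $T=1$, put $\nu=1+A$, and use the notation from the proof of Lemma
\ref{lem av}. Now $\theta=\nu t$ and $\mu=1/\nu$, so $V/\nu$ has to solve
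\eqref{NS} with the initial velocity $u_0/\nu$.

The theorem of Koch and Tataru \cite{KT} states the following. If $b$ is
divergence-free and small enough in $BMO^{-1}$, then the Picard iterates for
the integral form of \eqref{NS} with initial velocity $b$ converge, and are
bounded by $N|b|_{BMO^{-1}}$, in a norm which dominates
$\sup_\theta\theta^{1/2}|\cdot|_{L_\infty}$. Thus, if $R/\nu$ is small, the
iterates $V^n$ satisfy $[V^n]\le NR/\nu$. By \eqref{bil},
$$
|V^{n+1}|_X\le NR+N(R/\nu)|V^n|_X .
$$
For large $A$ the limit therefore satisfies $|V|_X\le NR$ and
$[V]\le NR/\nu$. By \eqref{cont} it is continuous in $\cH$ at $0$.

Next we estimate $Q(\theta):=\theta|DV_\theta|_{L_\infty}$. Differentiate the
integral equation started at time $\theta/2$, and use the standard bound
$|e^{r\Delta}\cS\dv F|_{L_\infty}\le Nr^{-1/2}|F|_{L_\infty}$. For large $A$ we
get
$$
Q(\theta)\le NR+N[V]\sup_{[\theta/2,\theta]}Q
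\le NR+\tfrac12\sup_{[\theta/2,\theta]}Q .
$$
By \eqref{GN}, $Q(\theta)\le NR\theta^{-1/4}$. Iterating the last inequality,
we conclude that $Q\le NR$.

In the original time variable, for $t\le1$,
$$
\|D^lU_t\|\le NR(\nu t)^{-l/2}\ \ (l\le3),\qquad
|U_t|_{L_\infty}\le\frac{NR}\nu\Big(\frac\nu t\Big)^{1/2},\qquad
|DU_t|_{L_\infty}\le\frac{NR}{\nu t}.
$$
Fix $A$ so large that Remark \ref{rem A2} applies, that
$|U_1|_{L_3}\le c_0/2$, and that $\Gamma_s^2\le s^{-\delta/24}$ for $s\le1$.
Then Assumption \ref{ass3} holds with $\rho_t=L^{1/40}t^{-4}$ for all large
$L$. Let $u$ and $\tau$ be given by Proposition \ref{prop}. In view of
Corollary \ref{cor}\,(ii), it remains to prove uniqueness up to $\tau$.

In the rest of the proof $N$ may depend on $R$ and $A$. Let $\tilde u$ be a
Leray--Hopf solution on $[0,\tilde\tau]$ starting from $u_0$. For $s\le1$ put
$K=s^{-1/3}$ and $\varphi=P_Ku_0$. By \eqref{EI},
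$$
\tfrac12\|\tilde u_{s\wedge\tilde\tau}-u_0\|^2
\le(u_0-\tilde u_{s\wedge\tilde\tau},u_0)
\le2R^2K^{-\delta}+|(\tilde u_{s\wedge\tilde\tau}-u_0,\varphi)| .
$$
We have $\|D\varphi\|\le NK$, $\|D^2\varphi\|\le NK^2$ and
$|D\varphi|_{L_\infty}\le NK^{5/2}$. So by \eqref{weak} the expectation of the
last term is at most $N(sK^{5/2}+s^{1/2}K)\le Ns^{1/6}$. Hence
$$
E\|\tilde u_{s\wedge\tilde\tau}-u_0\|\le Ns^{\delta/12},
$$
and the same estimate holds for $u_{s\wedge\tau}$.

Both solutions are bounded in $\cH$ by $\|u_0\|$. Therefore \eqref{stab} gives,
on $\{s\le\tau\wedge\tilde\tau\}$,
$$
\sup_{s\le t\le\tau\wedge\tilde\tau}\|\tilde u_t-u_t\|^2
\le2Rs^{-\delta/24}\big(\|\tilde u_{s\wedge\tilde\tau}-u_0\|
+\|u_{s\wedge\tau}-u_0\|\big).
$$
The expectation of the right-hand side is at most $Ns^{\delta/24}$. Letting
$s\downarrow0$, we see that almost surely $\tilde u=u$ on
$[0,\tau\wedge\tilde\tau]$.
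\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} A. Agresti, On the absence of blow-up in the 3D Navier--Stokes
equations with transport noise, arXiv:2607.15140.

\bibitem{AV1} A. Agresti and M. Veraar, Stochastic Navier--Stokes equations for
turbulent flows in critical spaces, \emph{Comm. Math. Phys.} 405 (2024), Paper
No. 43.

\bibitem{AV2} A. Agresti and M. Veraar, The critical variational setting for
stochastic evolution equations, \emph{Probab. Theory Related Fields} 188
(2024), 957--1015.

\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, Non-uniqueness of Leray
solutions of the forced Navier--Stokes equations, \emph{Ann. of Math.} 196
(2022), 415--455.

\bibitem{AX} M. S. Ayd{\i}n and F. Xu, The Navier--Stokes equations with
transport noise in critical $H^{1/2}$ space, arXiv:2511.04138.

\bibitem{CG} R. Cotter and I. Gy\"ongy, On uniqueness of solutions to
stochastic Navier--Stokes equations, arXiv:2606.29512.

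\bibitem{Fl} F. Flandoli, \emph{Random Perturbation of PDEs and Fluid Dynamic
Models}, Lecture Notes in Math. 2015, Springer, 2011.

\bibitem{FGL} F. Flandoli, L. Galeati and D. Luo, Quantitative convergence
rates for scaling limit of SPDEs with transport noise, \emph{J. Differential
Equations} 394 (2024), 237--277.

\bibitem{FGP} F. Flandoli, M. Gubinelli and E. Priola, Well-posedness of the
transport equation by stochastic perturbation, \emph{Invent. Math.} 180 (2010),
1--53.

\bibitem{FL} F. Flandoli and D. Luo, High mode transport noise improves
vorticity blow-up control in 3D Navier--Stokes equations, \emph{Probab. Theory
Related Fields} 180 (2021), 309--363.

\bibitem{Ga} L. Galeati, On the convergence of stochastic transport equations
to a deterministic parabolic one, \emph{Stoch. Partial Differ. Equ. Anal.
Comput.} 8 (2020), 833--868.

\bibitem{GK} I. Gy\"ongy and N. V. Krylov, On conditional uniqueness of
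solutions to stochastic Navier--Stokes equations, arXiv:2503.20645.

\bibitem{HPZZ} M. Hofmanov\'a, U. Pappalettera, R. Zhu and X. Zhu, Anomalous
and total dissipation due to advection by solutions of randomly forced
Navier--Stokes equations, arXiv:2305.08090.

\bibitem{HZZ} M. Hofmanov\'a, R. Zhu and X. Zhu, Non-uniqueness of Leray--Hopf
solutions for stochastic forced Navier--Stokes equations, \emph{Electron. J.
Probab.} 29 (2024).

\bibitem{Ho} E. Hopf, \"Uber die Anfangswertaufgabe f\"ur die hydrodynamischen
Grundgleichungen, \emph{Math. Nachr.} 4 (1951), 213--231.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, A viscous cascade
construction of nonunique Leray--Hopf solutions to the unforced 3D
Navier--Stokes equations, arXiv:2611.06117.

\bibitem{HWY} T. Y. Hou, Y. Wang and C. Yang, Nonuniqueness of Leray--Hopf
solutions to the unforced incompressible 3D Navier--Stokes equation,
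arXiv:2509.25116.

\bibitem{JS} H. Jia and V. \v Sver\'ak, Are the incompressible 3d
Navier--Stokes equations locally ill-posed in the natural energy space?,
\emph{J. Funct. Anal.} 268 (2015), 3734--3766.

\bibitem{Ka} T. Kato, Strong $L^p$-solutions of the Navier--Stokes equation in
$\bR^m$, with applications to weak solutions, \emph{Math. Z.} 187 (1984),
471--480.

\bibitem{KT} H. Koch and D. Tataru, Well-posedness for the Navier--Stokes
equations, \emph{Adv. Math.} 157 (2001), 22--35.

\bibitem{La} O. A. Ladyzhenskaya, \emph{The Mathematical Theory of Viscous
Incompressible Flow}, 2nd ed., Gordon and Breach, 1969.

\bibitem{Le} J. Leray, Sur le mouvement d'un liquide visqueux emplissant
l'espace, \emph{Acta Math.} 63 (1934), 193--248.

\bibitem{MR1} R. Mikulevicius and B. L. Rozovskii, Stochastic Navier--Stokes
equations for turbulent flows, \emph{SIAM J. Math. Anal.} 35 (2004),
1250--1310.

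\bibitem{MR2} R. Mikulevicius and B. L. Rozovskii, Global $L_2$-solutions of
stochastic Navier--Stokes equations, \emph{Ann. Probab.} 33 (2005), 137--176.

\bibitem{Pr} G. Prodi, Un teorema di unicit\`a per le equazioni di
Navier--Stokes, \emph{Ann. Mat. Pura Appl.} 48 (1959), 173--182.

\bibitem{Se} J. Serrin, The initial value problem for the Navier--Stokes
equations, in \emph{Nonlinear Problems}, Univ. of Wisconsin Press, 1963,
69--98.

\end{thebibliography}

\end{document}
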